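\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Ag{{\mathcal A}_g}
\def\HH{{\mathfrak H}_g}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Prym{\mathrm{Prym}}
\def\dR{\mathrm{dR}}
\def\an{\mathrm{an}}
\def\dg{\widehat{\deg}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sect}[thm]{}

\begin{document}

\title[Missing eigenvalues]{Missing eigenvalues and the Zilber--Pink conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study abelian varieties on whose holomorphic differentials a CM field acts with a missing eigenvalue. For such varieties, which may well be simple, we prove a case of the Zilber--Pink conjecture that applies to subvarieties of arbitrary dimension in any Shimura variety of Hodge type. The field and the isogeny class are allowed to vary. We give applications to jacobians and to Prym varieties.
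\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $g$. Put
$$H=H^1(A,\C),\qquad E=H^0(A,\Omega^1)\subset H .$$
Suppose that a CM field $K$ acts on $A$ up to isogeny, with $1$ acting as the identity. Each embedding $\sigma:K\to\C$ then has eigenspaces $E_\sigma\subset H_\sigma$, and
$$\dim E_\sigma+\dim E_{\bar\sigma}=\dim H_\sigma=\dim_K H^1(A,\Q).$$
We say that $\bar\sigma$ is a \emph{missing eigenvalue}, and that $\sigma$ is \emph{definite}, if $E_{\bar\sigma}=0$. For example, let $p$ be a prime and $f$ a polynomial of degree $n$ with simple roots, where $3\le n<p$. The field $\Q(\zeta_p)$ acts on the jacobian of $y^p=f(x)$ with multiplicities $[ni/p]$, so some eigenvalues are missing.

Zarhin \cite{Z} uses such multiplicities to show that certain Prym varieties are not isomorphic to jacobians. His argument needs an automorphism of the abelian variety, and this is lost under isogeny. The multiplicities themselves are not lost, so one may ask which of them occur for jacobians, or in any other family. The Zilber--Pink conjecture \cite{Pink} predicts that a type of endomorphisms occurs in a Zariski dense set of fibres only if a dimension count allows it. For CM fibres this is the Andr\'e--Oort conjecture, proved by Tsimerman \cite{Ts}. We treat the fibres that have enough missing eigenvalues.

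We need some notation. Fix $\Qb\subset\C$. The center $Z$ of $\End^0(A)=\End(A)\otimes\Q$ is a product of totally real fields and CM fields. We define $E_\sigma$, $H_\sigma$ and definiteness for homomorphisms $\sigma:Z\to\C$ as above, and put
$$U(A)=\bigoplus_{\sigma\ \mathrm{definite}}E_\sigma,\qquad u(A)=\dim U(A).$$
The number $u(A)$ is an isogeny invariant. It equals $g$ exactly when $A$ is of CM type. The space $U(A)$ contains the definite eigenspaces of every CM field that acts on an isogeny factor of $A$ (Lemma \ref{isotypic}).

Let $\Ag$ be a connected component of the moduli space over $\Qb$ of principally polarized abelian varieties of dimension $g$ with level $3$ structure. Write $A_x$ for the fibre at $x$. The Kodaira--Spencer map identifies $T_x\Ag$ with the space of symmetric maps $\xi:E\to H/E=E^\vee$. For a smooth point $x$ of a special subvariety $S\subset\Ag$, put
\begin{align*}
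c_S(x)&=\mathrm{codim}_{T_xS}\,\{\xi\mid \xi(U(A_x))=0\},\\
e_S(x)&=\mathrm{codim}_{T_xS}\,\{\xi\mid \xi\alpha^*=\alpha^*\xi\ \text{ for all }\alpha\in\End(A_x)\}.
\end{align*}
Thus $e_S(x)$ is the codimension in $S$ of the locus along which the endomorphisms of $A_x$ persist. We have $e_S(x)\ge c_S(x)$, because $(H/E)_\sigma=0$ for definite $\sigma$.

Let $V\subset S$ be an irreducible closed subvariety. An irreducible subvariety $W\subset V$ is \emph{anomalous} if $\dim W>0$ and
$$\dim\langle W\rangle-\dim W<\dim S-\dim V,$$
where $\langle W\rangle$ is the smallest weakly special subvariety containing $W$. The union $V^{\an}$ of the anomalous subvarieties is Zariski closed \cite{DR}. Let $V^\circ$ be the set of points of $V\setminus V^{\an}$ at which $S$ is smooth. Our main result is as follows.

\begin{thm}\label{main}
Let $S\subset\Ag$ be a special subvariety, and $V\subset S$ an irreducible closed subvariety defined over $\Qb$. Then:
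\begin{itemize}
\item[(i)] Only finitely many points $x\in V^\circ(\C)$ satisfy
$$c_S(x)\ge\dim V\quad\text{and}\quad e_S(x)>\dim V .$$
In particular, only finitely many satisfy $c_S(x)>\dim V$.
\item[(ii)] If $V$ is Hodge generic in $S$ and the adjoint group of $S$ is $\Q$-simple, then $V^\circ$ is open and dense in $V$.
\end{itemize}
\end{thm}

For $S=\Ag$ this takes an explicit form. Put
$$N(g,u)=ug-\frac{u(u-1)}2 .$$

\begin{thm}\label{siegel}
Let $V\subset\Ag$ be a Hodge generic irreducible closed subvariety defined over $\Qb$, and let $1\le u\le g$.
\begin{itemize}
\item[(i)] If $\dim V<N(g,u)$, the points $x\in V(\C)$ with $u(A_x)\ge u$ are not Zariski dense in $V$.
\item[(ii)] If $\dim V=N(g,u)$, the same holds once we discard the points for which $A_x$ has a $u$-dimensional isogeny factor of CM type.
\end{itemize}
\end{thm}

In the next statement, ``generally'' means ``at every complex point of some dense Zariski open subset of the parameter space''.

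\begin{thm}\label{curves}
\begin{itemize}
\item[(i)] Let $g\ge4$. Generally, the jacobian $J$ of a curve of genus $g$ has $u(J)\le2$ or has a $3$-dimensional isogeny factor of CM type. In particular, generally the following holds: if $J$ is simple and a CM field $K$ acts on it with a missing eigenvalue, then $\dim_KH^1(J,\Q)=2$ and only one eigenvalue is missing.
\item[(ii)] Let $g\ge3$. Generally, if the jacobian of a hyperelliptic curve of genus $g$ is simple, then no CM field acts on it with a missing eigenvalue.
\item[(iii)] Let $g\ge6$. Generally, the Prym variety $P$ of a double cover of a curve of genus $g$ branched at two points has $u(P)\le3$.
\item[(iv)] Let $p\ge11$ be a prime and $r\ge2$ an even integer. Let $f$ run over the odd polynomials of degree $2pr-1$ with simple roots. Let $\Prym(C_{f,p})$ be the Prym variety of the curve $y^p=f(x)$ for the involution $(x,y)\mapsto(-x,-y)$, as in \cite{Z}. Generally, $\Prym(C_{f,p})$ has no nonzero isogeny factor of CM type.
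\end{itemize}
\end{thm}

\begin{rem}
At a CM point we have $c_S=e_S=\dim S$, so for CM points Theorem \ref{main} is the Andr\'e--Oort theorem. We use the same arithmetic inputs as \cite{Ts}. Daw and Ren \cite{DR}, following Habegger and Pila \cite{HP}, reduced the Zilber--Pink conjecture to arithmetic hypotheses, chiefly a lower bound for Galois orbits. That bound is what we supply here. Unconditional cases have mostly concerned curves. Theorem \ref{siegel}(i) with $g=2$ and $u=1$ is the $E\times\mathrm{CM}$ problem. It was solved by Daw and Orr \cite{DO} under a hypothesis at the boundary, and in general in the work summarized in \cite{OAI}.

The bound on $\dim V$ in Theorem \ref{siegel} is sharp: if $\dim V\ge N(g,u)$, the points with a $u$-dimensional CM factor are dense \cite{ES,KU}. On the other hand, we do not prove the whole conjecture. We say nothing about points with $u(A_x)=0$, such as products of non-CM elliptic curves, or about the Prym varieties of \cite{Z} that have endomorphism ring $\Z[\zeta_p]$. Our finiteness statements are not effective.
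\end{rem}

\begin{rem}
Let us indicate how the hypotheses are used. The definite eigenspaces form a quotient $Q$ of the Hodge bundle. Its Arakelov degree is very small, because we can compare it with heights of CM abelian varieties (Theorem \ref{small}). The comparison uses Weil classes on a product with CM factors, a device of Deligne \cite{De}; comparisons of a similar kind appear in \cite{PST}.

In the other direction, the condition $c_S(x)\ge\dim V$ and the Ax--Schanuel theorem make $\det Q$ a big line bundle. So the degree of $Q$ controls the height of $x$ (Theorem \ref{big}). This step is modelled on the height inequalities of Habegger \cite{Ha} and of Dimitrov, Gao and Habegger \cite{DGH}. The two estimates together give large Galois orbits. Finally, the condition $e_S(x)>\dim V$ allows us to conclude by the Pila--Zannier counting method.
\end{rem}

In Section \ref{arith} we bound the degree of the definite eigenspaces. In Section \ref{geom} we prove the height inequality and the three theorems above. The Appendix (Section \ref{appen}) contains an integrality property of Hodge classes that is used in Section \ref{arith}.

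\section{Definite eigenspaces and their Arakelov degrees}\label{arith}

In this section $C$ and $\kappa$ denote positive constants that depend only on the dimension, and $C_\varepsilon$ may also depend on $\varepsilon>0$. Their values may change from line to line.

\begin{lem}\label{isotypic}
Let $B$ be an isogeny factor of $A$, and view $H^1(B,\C)$ inside $H^1(A,\C)$. If a CM field acts on $B$ and $\sigma$ is definite, then $H_\sigma(B)\subset U(A)$. If $B$ is of CM type, then $E(B)\subset U(A)$.
\end{lem}

\begin{proof}
In both cases the subspace lies in $E$ and is stable under the Mumford--Tate group $G$ of $A$. The commutant of $G$ in $\End(H)$ is $\End^0(A)\otimes\C$, so the isotypic components of $H$ are the eigenspaces of $Z$. If one irreducible summand of such a component has type $(1,0)$, then so does the whole component.
\end{proof}

\begin{sect}{\bf Degrees}.
Let $A$ be a principally polarized abelian variety over $\Qb$. From now on $H$ and $E$ also denote its algebraic de Rham cohomology and its space of invariant differentials. Choose a number field $L$ over which everything under discussion is defined and $A$ is semistable. The N\'eron model gives a lattice in $E$. At each complex place the polarization gives the Hodge metric on $H$, and hence on $E$. For this metric the lattice $H^1(A,\Z)$ has covolume $1$, and the adjoint of an endomorphism is its image under the Rosati involution $\dagger$.

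A subspace or quotient $W$ of $E$ inherits a lattice and metrics. We write $\dg W$ for its Arakelov degree divided by $[L:\Q]$. Up to an additive constant, $h(A)=\dg E$ is the stable Faltings height. Put $h^+(A)=\max(1,h(A))$. If $W\to W'$ is an isomorphism of vector spaces that maps the lattice into the lattice and has norm at most $T$ at every complex place, then
\begin{equation}\label{slope}
\dg W\le\dg W'+(\dim W)\log T .
\end{equation}
We use the following known facts.
\begin{itemize}
\item[(H1)] Every subspace $W\subset E$ has $\dg W\le Ch^+(A)$. Indeed, by Bost the maximal slope of $E^\vee$ is at most $Ch^+(A)$ \cite{Bo,Ga}, and $\dg W=h(A)+\dg (E/W)^\vee$.
\item[(H2)] If $B$ has complex multiplication by the ring of integers of a CM field $K$, then its Faltings height is at most $C_\varepsilon|\mathrm{disc}\,K|^\varepsilon$. This is deduced in \cite[\S3]{Ts} from the averaged Colmez formula \cite{AGHM,YZ}. An isogeny of degree $N$ changes the Faltings height by at most $\frac12\log N$.
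\item[(H3)] If $A$ is defined over a number field of degree $d$, then $\End(A_{\Qb})$ has a $\Z$-basis whose elements satisfy $\mathrm{Tr}(\alpha\alpha^\dagger)\le C(dh^+(A))^\kappa$. This follows from the Masser--W\"ustholz bound for the discriminant \cite{MW,GR} and Minkowski's theorem.
\item[(H4)] In the situation of (H3), a period matrix $\tau$ of $A$ in Siegel's fundamental domain, at any complex place, satisfies $\|\mathrm{Im}\,\tau\|\le Cdh^+(A)$. This is the matrix lemma \cite{Au}.
\end{itemize}
\end{sect}

\begin{sect}{\bf Projectors}.\label{proj}
Let $\Delta(A)$ be the least $T\ge2$ for which $Z$ is generated, as a $\Q$-algebra, by an element $\alpha\in\End(A)$ whose eigenvalues have absolute value at most $T$. In the situation of (H3),
\begin{equation}\label{Delta}
\Delta(A)\le C(dh^+(A))^\kappa .
\end{equation}
Indeed, in the basis of (H3) the structure constants are polynomially bounded, by Cramer's rule applied to the Gram matrix. So $Z$ is spanned by endomorphisms of polynomially bounded norm, and some combination of them with bounded integer coefficients generates $Z$.

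Let $\gamma$ be an endomorphism that generates a commutative $\dagger$-stable subalgebra of $\End^0(A)$, with eigenvalues of absolute value at most $T\ge2$. Let $D\le T^C$ be the absolute value of the discriminant of its minimal polynomial. The projectors $\epsilon_\sigma$ onto the eigenspaces of $\gamma$ are orthogonal at every complex place. By Lagrange interpolation, $D\epsilon_\sigma$ is a polynomial in $\gamma$ whose coefficients are algebraic integers.
\end{sect}

\begin{lem}\label{good}
An abelian variety over $\Qb$ on which a CM field $K$ acts with a missing eigenvalue has potentially good reduction everywhere.
\end{lem}

\begin{proof}
At a place of semistable reduction, let $Y$ be the character group of the torus in the Raynaud extension. Then $Y\otimes\Q$ is a $K$-vector space, and after extension of scalars it is a $K$-equivariant quotient of $E$. If $Y\ne0$, every embedding of $K$ therefore occurs in $E$.
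\end{proof}

\begin{lem}\label{weil}
Let $X$ be a principally polarized abelian variety over $\Qb$ with potentially good reduction everywhere. Let $\gamma\in\End(X)$ generate a $\dagger$-stable CM field $K$, with eigenvalues of absolute value at most $T\ge2$. Suppose that $\dim E_\tau=n$ for every embedding $\tau$ of $K$. Then for every $\tau$,
$$\dg E_{\bar\tau}\le\dg E_\tau+C\log T .$$
\end{lem}

\begin{proof}
Put $e=[K:\Q]$, and let $D$ and $\epsilon_\tau$ be as in \ref{proj}. The space $H^1(X(\C),\Q)$ has dimension $2n$ over $K$. Let $\lambda_1\le\dots\le\lambda_{2ne}$ be the successive minima of $H^1(X(\C),\Z)$. Choose lattice vectors $v_1,\dots,v_{2n}$, independent over $K$, with $\|v_j\|\le\lambda_{(j-1)e+1}$. By Minkowski's second theorem,
$$\prod_j\|v_j\|^e\le\prod_i\lambda_i\le C .$$
Put
$$w=\sum_\tau(D\epsilon_\tau v_1)\wedge\dots\wedge(D\epsilon_\tau v_{2n}).$$
The coordinates of $w$ are algebraic integers fixed by the Galois group, so $w\in H^{2n}(X(\C),\Z)$. The summand indexed by $\tau$ spans $\det H_\tau$, which has type $(n,n)$. Hence $w$ is a Hodge class, and $\|w\|\le T^C$.

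By Deligne's theorem \cite{De}, $w$ is an absolute Hodge class. So $w_{\dR}=(2\pi i)^nw$ is defined over a number field $L$, and for every $\iota:L\to\C$ we have $\iota(w_{\dR})=(2\pi i)^nw^\iota$ with $w^\iota$ a rational Hodge class on $X^\iota$. The polarization induces a bilinear form $\psi$ on $\bigwedge^{2n}H^1$. For a real class of type $(n,n)$, the square of its norm is its square for $\psi$. The integer $\psi(w,w)$ can be computed in algebraic de Rham cohomology, so it equals $\psi(w^\iota,w^\iota)$. Therefore $\|w^\iota\|=\|w\|$ for all $\iota$.

Enlarge $L$ so that $X$ extends to an abelian scheme over the ring of integers $\mathcal O_L$. Its de Rham cohomology is a lattice $\mathcal H\subset H$ that induces the given lattice in $E$. By Lemma \ref{integral}, $w_{\dR}\in\bigwedge^{2n}\mathcal H$. Applying $\bigwedge^{2n}(D\epsilon_\tau)$, we get a nonzero element of $\det(\mathcal H\cap H_\tau)$ whose norm is at most $T^C$ at every complex place. Thus
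$$\dg E_\tau+\dg(H_\tau/E_\tau)=\dg H_\tau\ge-C\log T .$$
Finally, the polarization gives a nondegenerate pairing of $H_\tau/E_\tau$ with $E_{\bar\tau}$. It is integral on the lattices and has bounded norm. By \eqref{slope}, $\dg(H_\tau/E_\tau)\le-\dg E_{\bar\tau}+C$, and the lemma follows.
\end{proof}

Let $Q(A)$ be the quotient of $E$ by the sum of the $E_\sigma$ with $\sigma$ not definite. The orthogonal complement of that sum in $E$ is $U(A)$.

\begin{thm}\label{small}
For every principally polarized abelian variety $A$ over $\Qb$ and every $\varepsilon>0$,
$$\dg Q(A)\le C_\varepsilon\Delta(A)^\varepsilon .$$
\end{thm}

\begin{proof}
Put $\Delta=\Delta(A)$, let $\alpha$ be a generator of $Z$ that realizes it, and let $D\le\Delta^C$ be as in \ref{proj}. The maps $D\epsilon_\sigma$ and \eqref{slope} give
$$\dg Q(A)\le\sum_{\sigma\ \mathrm{definite}}\dg E_\sigma+C\log\Delta .$$
So it suffices to bound $\dg E_\sigma$ for one definite $\sigma$.

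Let $K$ be the factor of $Z$ through which $\sigma$ factors, $\epsilon_K$ the corresponding idempotent, and $a\in K$ the component of $\alpha$. Then $K=\Q(a)$ is a CM field and $|\mathrm{disc}\,K|\le\Delta^C$. Let $A_K$ be the image of $D\epsilon_K\in\End(A)$. The kernel of the induced polarization on $A_K$ is killed by $D$, so this polarization has degree at most $\Delta^C$.

Put $n=\dim_KH^1(A_K,\Q)$. Since $\dim E_\tau+\dim E_{\bar\tau}=n$, there are CM types $\Phi_1,\dots,\Phi_n$ of $K$ such that each embedding $\tau$ belongs to exactly $\dim E_{\bar\tau}$ of them. In particular, $\sigma$ belongs to none. Let $B_j^0=\C^{\Phi_j}/\Phi_j(\mathcal O_K)$.

The elements $a^i-\bar a^i$, $0\le i<[K:\Q]$, have size at most $\Delta^C$ and span the totally imaginary part of $K$. So there are totally imaginary $\eta\in\mathcal O_K$ of size at most $\Delta^C$ with any prescribed signs. For suitable signs, $\mathrm{Tr}_{K/\Q}(\eta x\bar y)$ is a polarization of $B^0_j$ of degree at most $\Delta^C$, and its Rosati involution is complex conjugation on $K$.

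Each of these polarizations is the pull-back of a principal polarization under an isogeny of degree at most $\Delta^C$. Call these isogenies $\phi_0:A_K\to A'$ and $\phi_j:B_j^0\to B_j$, and let $N\le\Delta^C$ be the product of their degrees. Put
$$B=B_1\times\dots\times B_n,\qquad X=A'\times B .$$
The field $K$ acts on $X$ and is $\dagger$-stable, and $\gamma=Na$ is an endomorphism of $X$. Every embedding of $K$ has multiplicity $n$ on $X$. By Lemma \ref{good}, $X$ has potentially good reduction everywhere. So Lemma \ref{weil} applies.

We have $E_\sigma(X)=E_\sigma(A')$ and $E_{\bar\sigma}(X)\subset E(B)$. Pull-back by $N\phi_0^{-1}:A'\to A$ maps $E_\sigma(A)$ isomorphically onto $E_\sigma(A')$ and has norm $N$. By \eqref{slope}, Lemma \ref{weil} and (H1),
$$\dg E_\sigma(A)\le\dg E_{\bar\sigma}(X)+C\log\Delta\le Ch^+(B)+C\log\Delta .$$
By (H2), $h^+(B)\le C_\varepsilon\Delta^\varepsilon$. This ends the proof.
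\end{proof}

\section{Special subvarieties, jacobians and prymians}\label{geom}

We fix $V\subset S$ as in Theorem \ref{main} and put
$$\nu=\dim S-\dim V .$$
Constants may now depend on $V$ and $S$.

\begin{sect}{\bf The Ax--Schanuel theorem}.
Let $q:\HH\to\Ag(\C)$ be the uniformization by Siegel space. We view $\HH$ as an open subset of the Grassmannian of Lagrangian subspaces of $\C^{2g}$, by sending $\tau$ to the space $F_\tau$ of holomorphic differentials. Each irreducible component $X$ of $q^{-1}(S)$ is open in a smooth projective subvariety $\check X$ of this Grassmannian. If $q(\tau)$ is a smooth point of $S$, exactly one component passes through $\tau$.

We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT} through two consequences drawn in \cite[\S\S5--7]{DR}. The first is that $V^{\an}$ is Zariski closed. The second is the following.
\begin{itemize}
\item[(AS)] Let $\mathcal N\subset q^{-1}(V)$ be an irreducible analytic germ of positive dimension. If $\mathcal N$ lies in an algebraic subvariety of the Grassmannian of dimension at most $\nu$, then $q(\mathcal N)\subset V^{\an}$.
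\end{itemize}
To see this, call $\dim\mathcal N^{\mathrm{Zar}}-\dim\mathcal N$ the defect of $\mathcal N$. It is less than $\nu$. Enlarge $\mathcal N$ to an intersection component of $q^{-1}(V)$ that is maximal among those of no larger defect. By the weak Ax--Schanuel theorem of \cite[\S5]{DR}, the Zariski closure of this component is weakly special. So its image is an anomalous subvariety.
\end{sect}

\begin{sect}{\bf Quotients of the Hodge bundle}.
Fix $r\ge1$. Let $\mathrm{Gr}\to V$ be the Grassmann bundle of rank $r$ quotients of the Hodge bundle $E$, and $Q$ its tautological quotient. For a complex point $y$ of $\mathrm{Gr}$ over $x$, let $U_y\subset E_x$ be the orthogonal complement of the kernel of $E_x\to Q_y$. Call $y$ \emph{admissible} if $x\in V^\circ$ and
$$\mathrm{codim}_{T_xS}\{\xi\mid\xi(U_y)=0\}\ge\dim V .$$
This condition is open in the complex topology.
\end{sect}

\begin{lem}\label{positive}
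Let $Y\subset\mathrm{Gr}$ be an irreducible subvariety of positive dimension whose smooth locus contains an admissible point. Then the Chern form $\omega$ of $\det Q$, for the Hodge metric, is semipositive on the smooth locus of $Y$ and strictly positive at some point.
\end{lem}

\begin{proof}
Let $E'$ be the kernel of $E\to Q$. For a tangent vector $v$ to $Y$, let $\xi_v:E\to H/E$ be its Kodaira--Spencer map, and $\beta_v:E'\to Q$ the second fundamental form of $E'\subset E$. Griffiths' formula for the curvature of $E$ and the formula for the curvature of a quotient show that, up to a positive factor,
$$\omega(v,\bar v)=\|\xi_v|_U\|^2+\|\beta_v\|^2\ge0 .$$

Suppose that $\omega$ is nowhere strictly positive. Choose an open set of admissible smooth points on which $\omega$ has constant rank. Since $\omega$ is closed and of type $(1,1)$, its kernel defines a foliation with complex leaves of positive dimension. Let $\Gamma$ be a germ of a smooth curve in a leaf, centered at $y$.

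Along $\Gamma$ we have $\beta=0$. So the Chern connection of $E$ preserves $E'$, and hence also its orthogonal complement $U$. On sections of $E$, the Gauss--Manin connection is the sum of the Chern connection and $\xi$, and $\xi|_U=0$. Thus $U$ is flat along $\Gamma$. In a local trivialization it is a fixed subspace $U_0\subset\C^{2g}$.

The curve $\Gamma$ is not contained in a fibre of $\mathrm{Gr}\to V$, since otherwise $E$ and $U$, and therefore $E'$, would be constant on it. So $\Gamma$ gives a curve germ $\mathcal N\subset q^{-1}(V)$, centered at some $\tau\in X$, that lies in
$$\{F\in\check X\mid U_0\subset F\}.$$
The Zariski tangent space of this set at $\tau$ is $\{\xi\in T_{q(\tau)}S\mid\xi(U_0)=0\}$. Its dimension is at most $\nu$, because $y$ is admissible. By (AS), $q(\tau)\in V^{\an}$, which is a contradiction.
\end{proof}

\begin{thm}\label{big}
There is a constant $C$ such that every admissible point $y\in\mathrm{Gr}(\Qb)$, with image $x\in V$, satisfies
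$$h^+(A_x)\le C\max(1,\dg Q_y).$$
\end{thm}

\begin{proof}
By noetherian induction it suffices to prove the inequality on a dense open subset of any irreducible $Y\subset\mathrm{Gr}$ in which the admissible algebraic points are dense. We may assume $\dim Y>0$. Then Lemma \ref{positive} applies to $Y$.

By Gabber's lemma \cite[1.6]{De2} and resolution of singularities, there is a projective scheme $\mathcal Y$ over the ring of integers of a number field with the following properties.
\begin{itemize}
\item[(a)] Its generic fibre $\bar Y$ is smooth. The complement $Y'$ of a normal crossings divisor in $\bar Y$ maps dominantly and generically finitely to $Y$.
\item[(b)] The universal abelian scheme over $Y'$ extends to a semiabelian scheme over $\mathcal Y$.
\item[(c)] The bundle $Q$ extends to a locally free quotient $\mathcal Q$ of the Hodge bundle $\mathcal E$ of this semiabelian scheme.
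\end{itemize}
(For (c), pass to the closure of $Y'$ in the Grassmann bundle of $\mathcal E$.) At an algebraic point of $Y'$, the bundles $\mathcal E$ and $\mathcal Q$ give the lattices used in Section \ref{arith}.

Let $s$ be a section that defines the boundary divisor, with a smooth norm $\|s\|<1/2$. The Hodge metric on $\mathcal E$ has logarithmic singularities \cite{Mu,FC}: its ratio to a smooth metric lies between $|\log\|s\||^{-C}/C$ and $C|\log\|s\||^C$. The same is then true on $\det\mathcal Q$ and $\det\mathcal E$. This has two consequences.

First, the local weights of the Hodge metric on $\det\mathcal Q$ are plurisubharmonic on $Y'$ and are $O(1+|\log|\log\|s\|||)$. So they extend to plurisubharmonic functions across the boundary. The resulting positive current is smooth and strictly positive on some open set. By Boucksom's theorem \cite{Bou}, the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of such a current. Hence $\det\mathcal Q$ is big on $\bar Y$. Let $h_M\ge1$ be a Weil height for an ample line bundle $M$ on $\bar Y$. On a dense open subset we get
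$$h_M\le Ch_{\det\mathcal Q}+C .$$

Second, the average of $|\log\|s\||$ over the conjugates of a point $y\in Y'(\Qb)$ is at most $Ch_M(y)$. By concavity of the logarithm,
$$|\dg Q_y-h_{\det\mathcal Q}(y)|+|h(A_x)-h_{\det\mathcal E}(y)|\le C(1+\log h_M(y)).$$
Together these give $h_M(y)\le C\max(1,\dg Q_y)$ on a dense open subset. They also give $h^+(A_x)\le Ch_M(y)$, which ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) We may assume $\dim V>0$. Let $\Sigma$ be the set of points in question.

{\bf Step 1: the points of $\Sigma$ are algebraic.} Suppose $x\in\Sigma$ is not. Its Zariski closure $W$ over $\Qb$ has positive dimension, and the endomorphisms of $A_x$ extend over an \'etale neighbourhood of $x$ in $W$. So the germ of $W$ at $x$ lifts into the set of $F\in\check X$ that are stable under these endomorphisms. At the point over $x$, this set has a Zariski tangent space of dimension $\dim S-e_S(x)<\nu$. By (AS), $x\in V^{\an}$, a contradiction.

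{\bf Step 2: a height bound.} Let $L_0$ be a number field over which the universal family, $S$, $V$ and the Zariski closure of $V^{\an}\cap V(\Qb)$ are defined. The numbers $c_S$ and $e_S$ are defined algebraically, so $\Sigma$ is stable under $\mathrm{Gal}(\Qb/L_0)$.

Let $x\in\Sigma$ and $d=[L_0(x):L_0]$. The point $(x,Q(A_x))$ is admissible, for $r=u(A_x)\ge1$. By Theorems \ref{big} and \ref{small} and by \eqref{Delta},
$$h^+(A_x)\le C_\varepsilon\Delta(A_x)^\varepsilon\le C_\varepsilon(dh^+(A_x))^{\kappa\varepsilon}.$$
Taking $\varepsilon=1/(2\kappa)$, we obtain
\begin{equation}\label{hd}
h^+(A_x)\le Cd .
\end{equation}
By Faltings' finiteness theorem for points of bounded height and degree, it remains to bound $d$.

{\bf Step 3: counting.} Let $\Omega\subset\HH$ be a finite union of translates of an open Siegel set, large enough to contain a fundamental domain for $\Ag$ made of translates of Siegel's fundamental domain. The restriction of $q$ to $\Omega$ is definable in $\R_{\mathrm{an},\exp}$ \cite{PS}. Let $\mathcal D$ be the definable set of pairs $(M,\tau)$ such that:
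\begin{itemize}
\item $M=(M_i)$ is a tuple of $4g^2$ real $2g\times2g$ matrices;
\item $\tau\in\Omega$ and $q(\tau)\in V^\circ$;
\item every $M_i$ preserves $F_\tau$;
\item the vectors $\xi\in T_{q(\tau)}S$ that commute with every $M_i$ form a space of dimension less than $\nu$.
\end{itemize}

For each of the $d$ conjugates $x'$ of $x$, choose a lift $\tau'$ in the fundamental domain. Let $M'$ consist of the matrices on $H^1(A_{x'},\Z)$ of a basis as in (H3), completed by zeros. Then $(M',\tau')\in\mathcal D$, because $e_S(x')>\dim V$. By (H4) and \eqref{hd}, the Gram matrix of the Hodge metric and its inverse have entries at most $Cd^2$. So by (H3) and \eqref{hd}, the entries of $M'$ are integers of size at most $T=Cd^{\kappa'}$, for a constant $\kappa'$.

We now apply the counting theorem of Habegger and Pila \cite[Corollary 7.2]{HP}. It says that for each $\delta>0$ there is $C_\delta$ with the following property. If more than $C_\delta T^\delta$ distinct points $\tau$ occur in pairs $(M,\tau)\in\mathcal D$ with $M$ rational of height at most $T$, then $\mathcal D$ contains a continuous path $(M(t),\tau(t))$ with $M(t)$ semialgebraic and $\tau(t)$ not constant. Taking $\delta=1/(2\kappa')$, we get such a path as soon as $d$ is large.

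The path $\tau(t)$ lies over the smooth locus of $S$, so it stays in one component $X$. The complex Zariski closure $\Gamma$ of the path $M(t)$ has dimension at most $1$. Consider
$$I=\{(M,F)\in\Gamma\times\check X\mid M_iF\subset F\ \text{ for all }i\}.$$
At each point of the path, the fibre of $I\to\Gamma$ has a Zariski tangent space of dimension less than $\nu$. So the path lies in the union of the components of $I$ of dimension at most $\nu$. Let $\Lambda\subset\check X$ be the closure of the image of this union; then $\dim\Lambda\le\nu$.

The analytic set $\Lambda\cap q^{-1}(V)$ contains the nonconstant path $\tau(t)$, so it has positive dimension at some point of that path. By (AS), this point lies over $V^{\an}$. That contradicts the definition of $\mathcal D$. Hence $d$ is bounded, and (i) follows.

(ii) The set $V^\circ$ is open, so we need only one point of it. Let $x\in V$ be Hodge generic in $S$. The singular locus of $S$ is a union of smaller special subvarieties, so $S$ is smooth at $x$. A weakly special subvariety of $S$ through $x$ is an orbit of a normal $\Q$-subgroup of the generic Mumford--Tate group. By simplicity, it is a point or all of $S$. Thus any $W\subset V$ of positive dimension through $x$ has $\dim\langle W\rangle-\dim W\ge\nu$, and $x\in V^\circ$.
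\end{proof}

\begin{proof}[Proof of Theorem \ref{siegel}]
Take $S=\Ag$ and put $U=U(A_x)$. The symmetric maps that kill $U$ are the symmetric forms on $E/U$. Hence $c_S(x)=N(g,u(A_x))$, which increases strictly with $u(A_x)$. Theorem \ref{main} now gives (i), and it gives (ii) for the points with $u(A_x)>u$.

Suppose that $u(A_x)=u$ and $e_S(x)=c_S(x)$. It remains to show that $A_x$ has a CM factor of dimension $u$. Let $\mathcal I$ be the set of $\sigma:Z\to\C$ for which neither $\sigma$ nor $\bar\sigma$ is definite. Then $E/U=\bigoplus_{\sigma\in\mathcal I}E_\sigma$, with all summands nonzero. A form commutes with $Z$ only if it makes $E_\sigma$ and $E_\tau$ orthogonal whenever $\tau\ne\bar\sigma$. By assumption every symmetric form on $E/U$ commutes with $Z$, so $\mathcal I$ has at most one element.

If $\mathcal I=\{\sigma\}$, then $\sigma$ is real. All embeddings of a totally real factor of $Z$ lie in $\mathcal I$, so $\sigma$ comes from a factor $\Q$ of $Z$. In either case $U\oplus\bar U$ is the cohomology of a $u$-dimensional isogeny factor of $A_x$. Every eigenspace of the center on this factor has pure Hodge type, so the factor is of CM type.
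\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
The closures of the loci of jacobians and of hyperelliptic jacobians are Hodge generic, since their monodromy groups are Zariski dense in $\mathrm{Sp}_{2g}$. Their dimensions are
$$3g-3=N(g,3)\quad\text{and}\quad 2g-1=N(g,2).$$
Theorem \ref{siegel}(ii) gives the first assertion of (i). It also shows that, generally, a simple hyperelliptic jacobian has $u\le1$.

Now let a CM field $K$ act on a simple $J$ with $k\ge1$ missing eigenvalues, and put $n=\dim_KH^1(J,\Q)$. By Lemma \ref{isotypic}, $u(J)\ge kn$. If $n=1$, then $u(J)=g$. This gives the rest of (i), and (ii).

(iii) The closure of this Prym locus has dimension at most $3g-1<N(g,4)$. It contains the jacobians of genus $g$: let the two branch points move onto a rational tail, with trivial cover over the component of genus $g$. So it is Hodge generic, and Theorem \ref{siegel}(i) applies.

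(iv) Put $m=pr-1$ and $K=\Q(\zeta_p)$. Let $V$ be the closure of the family (with level structure) and $S$ the smallest special subvariety containing $V$. Rescaling $x$ and $f$ does not change the Prym variety, so $\dim V\le m-1$.

By \cite[Theorem 1.1]{Z}, $K$ acts on the Prym variety with eigenspaces $E_j\subset H_j$, $1\le j\le p-1$, where $\dim H_j=m$ and
$$a_j=\dim E_j=\begin{cases}rj&\text{if $j$ is even,}\\ rj-1&\text{if $j$ is odd.}\end{cases}$$
By the same theorem, some members have endomorphism algebra $K$. Hence the Hodge generic members do too, and their Mumford--Tate group $G$ acts irreducibly on each $H_j$.

We determine $G$ by the method of \cite{Ri,XZ}. The integers $a_2=2r$ and $m-a_2$ are positive and coprime, since $r$ is even. By a lemma of Serre \cite[Proposition 5]{Se}, a connected reductive group that acts irreducibly on a space, and contains a cocharacter with weights $0$ and $1$ of coprime positive multiplicities, maps onto the full linear group. So $\mathrm{Lie}\,G^{\mathrm{der}}_\C$ maps onto $\mathfrak{sl}(H_2)$. By Galois conjugation it maps onto every $\mathfrak{sl}(H_j)$.

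Let $1\le j<k\le(p-1)/2$. If the image in $\mathfrak{sl}(H_j)\oplus\mathfrak{sl}(H_k)$ were the graph of an isomorphism, the Hodge gradings would give $a_j(m-a_j)=a_k(m-a_k)$. This is impossible, as $a_j<a_k<m/2$. Since $H_{p-j}$ is dual to $H_j$, we conclude that
$$\mathrm{Lie}\,G^{\mathrm{der}}_\C=\bigoplus_{j=1}^{(p-1)/2}\mathfrak{sl}(H_j).$$
The Galois group permutes these factors transitively, so $G^{\mathrm{ad}}$ is $\Q$-simple. Moreover, $T_xS$ is the direct sum over $j\le(p-1)/2$ of the spaces of bilinear forms on $E_j\times E_{p-j}$.

Suppose that a member $A_x$, with $x\in V^\circ$, has a nonzero CM factor. The sum of the CM isotypic components of $H^1(A_x,\Q)$ is a nonzero $K$-vector space. By Lemma \ref{isotypic}, for every $j$ the space $U(A_x)$ therefore meets $E_j$ or $E_{p-j}$ nontrivially. Killing a nonzero vector imposes at least $\min(a_j,a_{p-j})$ conditions on a bilinear form on $E_j\times E_{p-j}$. Hence, for $p\ge11$,
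$$c_S(x)\ge\sum_{j=1}^{(p-1)/2}a_j\ge\frac{r(p^2-1)}8-\frac{p+1}4>pr-2\ge\dim V .$$
Theorem \ref{main} ends the proof.
\end{proof}

\section{Appendix: integrality of Hodge classes}\label{appen}

\begin{lem}\label{integral}
Let $L\subset\C$ be a number field and $\mathcal X$ an abelian scheme over $\mathcal O_L$ with generic fibre $X$. Let $w\in H^{2n}(X(\C),\Z(n))$ be a Hodge class whose de Rham component $w_{\dR}$ is defined over $L$. Then $w_{\dR}\in H^{2n}_{\dR}(\mathcal X/\mathcal O_L)$.
\end{lem}

\begin{proof}
We check this at a place above a prime $\ell$, with completion $F$. We are free to enlarge $L$. By \cite{De} we may assume that the $\ell$-adic component of $w$ is Galois invariant. It then defines a Galois-equivariant map
$$w_\ell:H^{2n}_{\text{\'et}}(\P^n_{\bar F},\Z_\ell)=\Z_\ell(-n)\longrightarrow H^{2n}_{\text{\'et}}(X_{\bar F},\Z_\ell).$$
By the theorem of Blasius and Wintenberger \cite{Bl}, Hodge classes on abelian varieties are compatible with the de Rham comparison isomorphism. (See \cite[\S11]{IIK} for the version of that isomorphism used below.) So $D_{\dR}(w_\ell)$ sends the $n$th power of the hyperplane class to $w_{\dR}$.

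By \cite[Theorem 8.7]{CK}, which builds on \cite{BMS}, there is a functor $T\mapsto T_{\dR}$ with the following properties. It takes a Galois-stable lattice $T$ in a de Rham representation to an $\mathcal O_F$-lattice in $D_{\dR}(T\otimes\Q_\ell)$. If $\mathcal W$ is smooth and proper over $\mathcal O_F$ with torsion-free de Rham cohomology, then
$$H^i_{\text{\'et}}(\mathcal W_{\bar F},\Z_\ell)_{\dR}=H^i_{\dR}(\mathcal W/\mathcal O_F).$$
This applies to $\P^n$ and to $\mathcal X$. By functoriality, $D_{\dR}(w_\ell)$ maps $H^{2n}_{\dR}(\P^n/\mathcal O_F)$ into $H^{2n}_{\dR}(\mathcal X/\mathcal O_F)$. The first of these contains the $n$th power of the hyperplane class, so the second contains $w_{\dR}$.
\end{proof}

\end{document}
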